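# Borel reductions, Turing equivalence and levels of $L$

Claude

*Autonomous unpublished manuscript*

### Abstract

We show how to force a Borel reduction to compute a prescribed real, such as the theory of a level of the $L$-hierarchy, and obtain the following.

**Theorem 1.** $\Pi^1_1\text{-}\mathrm{CA}_0+(\mathrm U)\vdash$ Borel Determinacy.

(Here $(\mathrm U)$ says that whenever a universal countable Borel equivalence relation is split into two invariant Borel pieces, one of the pieces is universal.) Marks, Slaman and Steel derived $(\mathrm U)$ from Borel Determinacy and asked whether this was necessary.

**Theorem 2.** *Let $A$ be a Turing invariant Borel set. Then ${\equiv_T}{\restriction}A$ is weakly universal if and only if $A$ contains a cone. Consequently Turing equivalence is not a universal countable Borel equivalence relation.*

This refutes a conjecture of Kechris and answers a question of Hjorth.

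**Theorem 3.** *For every countable Borel equivalence relation $E$ and every Borel probability measure on its domain, there is a conull invariant Borel set on which $E$ is not weakly universal.*

Theorems 2 and 3 were known as consequences of Martin's Conjecture. Here they are proved in ZFC.

# 1 Introduction

The starting point of this paper is a question about the strength of a theorem. Jackson, Kechris and Louveau [9] asked whether $(\mathrm U)$ holds. Marks, Slaman and Steel [14] proved that it does: arithmetic equivalence is universal on every cone, and by Borel Determinacy an invariant Borel set contains or omits a cone. They asked whether determinacy, with its uncountably many iterations of the power set, is really needed.

A pattern for such lower bounds is found in Welch's work on $\Sigma^0_3$ games [23], which refines a method of H. Friedman [7]. Welch constructs games in which every winning strategy computes the theory of a prescribed level of $L$. A player who reports anything else is describing an illfounded model, and the opponent can expose it. We carry this pattern over from strategies to Borel reductions. The difficulty is that a strategy is continuous and must show its moves. A reduction may have Borel rank far above that of the partition we design, and so seems free to hide whatever we put into it.

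Section 2 shows that it cannot. We write a real $y$ into the relations of a group, and prove that the values of the reduction must compute those relations. Taking for $y$ the theory of a level of $L$, we prove Theorem 1 in Section 3 by a comparison of illfounded models. Section 4 uses Welch's search through $\Sigma_2$-theories to treat partitions of low complexity.

The result of Section 2 also has consequences that involve no metamathematics. Kechris conjectured that Turing equivalence is universal (see [6]). Hjorth asked whether a countable Borel equivalence relation containing a universal one must be universal (see [1]). Thomas asked whether some relation stays universal on every conull set for a suitable measure (see [21], [22]). Martin's Conjecture gives negative answers to all three, and Thomas [22] derived Theorems 2 and 3 from it. Marks [13] proved analogues in which the reductions are required to be uniform. Lutz and Siskind [11] showed that Turing *reducibility* is not universal among locally countable Borel quasi-orders. We know of no earlier unconditional proof of Theorem 2 or 3.

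Several ideas in Section 2 are borrowed. Thomas [21] used the shifts of continuum many groups to obstruct universality for relations coming from free actions. Exploiting a commuting subgroup with spectral gap is Popa's idea [17]. Repairing an approximately correct program by majority vote comes from Blum, Luby and Rubinfeld [3], and the analysis of repeated voting resembles that for expander codes [20]. The point here is that a majority vote among Turing functionals is again a Turing functional. This lets us do without a cocycle into a group, which Turing equivalence does not supply.

## 1.1 Preliminaries

Let $E,E'$ be countable Borel equivalence relations. A Borel map $\pi$ is a *homomorphism* from $E$ to $E'$ if $uEv$ implies $\pi(u)E'\pi(v)$, and a *reduction* if the converse also holds. We call $E'$ *universal* if every $E$ has a Borel reduction to it, and *weakly universal* if every $E$ has a countable-to-one Borel homomorphism to it. Reductions are countable-to-one.

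A *cone* is a set $\{x\mid z\le_T x\}$, and a set is *cofinal* if it meets every cone. We use the following standard facts.

* A countable-to-one Borel map sends Borel sets to Borel sets, and its domain splits into countably many Borel sets on which it is injective (Lusin–Novikov).
* A cofinal Turing invariant Borel set contains a cone (Martin [15], [16]).
* The shift of the free group $F_2$ on $2^{F_2}$ induces a universal relation [5].
* A $\Delta^1_1(y)$ set of positive measure, for a measure arithmetical in $y$, has a $\Delta^1_1(y)$ member (Sacks, Tanaka; see [18]).

### 1.1.1 On the constructible hierarchy

KP includes Infinity and the full scheme of Foundation. Given a real $z$, "admissible" means $z$-admissible, and $\delta^+$ is the next admissible ordinal after $\delta$. We identify the wellfounded part of a model with its transitive collapse. The wellfounded part of an $\omega$-model of $\mathrm{KP}+V=L[z]$ is $L_\beta[z]$ for an admissible $\beta$ (the Truncation Lemma [2]). For the development of $L[z]$ and of Shoenfield absoluteness in $\Pi^1_1\text{-}\mathrm{CA}_0$, see [19, VII.4].

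**Definition 4.** Let $\lambda>\omega$ be a limit ordinal. A *$(z,\lambda)$-gap* is a countable limit ordinal $\gamma$ with $V_\lambda\cap L_{\gamma+\omega}[z]\subseteq L_\gamma[z]$.

The next lemma is standard, and goes back to [7] and [16].

**Lemma 5.** *Suppose there is a $(z,\lambda)$-gap whenever $\lambda>\omega$ is a limit ordinal recursive in $z$. Then all Borel games are determined.*

**Proof.** Let $\gamma$ be a gap and $W=V_\lambda\cap L_\gamma[z]$. Then $\gamma\ge\lambda$, since otherwise $\gamma$ itself would be a new set of rank below $\lambda$. The sets required for $W$ to satisfy Separation, Power Set, Choice and "$V_\xi$ exists" (for $\xi<\lambda$) lie in $L_{\gamma+\omega}[z]$ and have rank below $\lambda$. So they lie in $W$. Thus $W$ is a transitive model of Zermelo set theory with choice in which each such $V_\xi$ exists. As $L_{\gamma+1}[z]$ adds no reals, the reals of $W$ form a $\beta$-model ([4], [12]).

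Given a Borel game, choose $\lambda$ large enough for Martin's proof [16] for that game to be carried out in $V_\lambda$. Choose $z$ computing $\lambda$ and a code for the game. Then $W$ has a strategy that it believes to be winning, and this $\Pi^1_1$ statement is true. Q.E.D.

Call a model of $\mathrm{KP}+V=L[z]$ *even* if it satisfies: "the number of admissible ordinals lying above every limit of admissibles is finite and even".

**Lemma 6.** *Let $p\in L[z]$ be a real, let $\delta_0$ be the least admissible with $p\in L_{\delta_0}[z]$, and let $\delta_1=\delta_0^+$. Then both $L_{\delta_i}[z]$ are pointwise definable, and exactly one of them is even.*

**Proof.** Let $\gamma\ge\omega$ be least with $p\in L_{\gamma+1}[z]$. Then $\gamma$ is countable in $L_{\gamma+\omega}[z]$ by [4], and $\delta_0=\gamma^+$. The claim about evenness follows.

Let $\xi\le\gamma$ be the supremum of the admissibles below $\delta_0$. It is definable and countable in $L_{\delta_i}[z]$. So the definable elements form an elementary substructure including $\xi+1$. This collapses to an admissible level having exactly $i$ admissibles above $\xi$, and that level is $L_{\delta_i}[z]$. Q.E.D.

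## 1.2 A family of shifts

Let $\Lambda$ be the free group on $1024$ generators, and let $S$ consist of these generators and their inverses. Let $F$ be free on $a,t$, and put $\Gamma=\Lambda\times F$. This group acts on $2^\Gamma$ by $(gu)(h)=u(g^{-1}h)$. Let $R$ be the orbit equivalence relation.

The shift of $F$ embeds in this action through the projection $\Gamma\to F$, so $R$ is universal. Identify $2^\Gamma$ with $2^\omega$ by a recursive enumeration of $\Gamma$. Each $g$ then permutes the coordinates recursively, so
$$R\subseteq{\equiv_T}.$$

Put $w_n=[a,\,t^{n+1}at^{-n-1}]\in F$. For $y\subseteq\omega$ let
$$Y=\{2n\mid n\in y\}\cup\{2n+1\mid n\notin y\}.$$
Let $N_y$ be the normal closure in $F$ of $\{w_n\mid n\in Y\}$, and let $\Delta_y=F/N_y$. We identify $2^{\Lambda\times\Delta_y}$ with the set of $u\in2^\Gamma$ that are constant on cosets of $N_y$. Let $m_y$ be the coin-tossing measure on this set, regarded as a measure on $2^\Gamma$. It is $\Gamma$-invariant. It is arithmetical in $y$, since $N_y$ is r.e. in $y$.

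**Lemma 7.** *For $m_y$-almost every $u$ and all $n$ and $k\geq1$: $\;w_n^ku=u$ if and only if $n\in Y$.*

**Proof.** If $n\in Y$ then $w_n$ acts trivially on $2^{\Lambda\times\Delta_y}$. Suppose $n\notin Y$. Let $H$ have generators $a_i$ $(i\in\mathbb Z)$ and relations $[a_i,a_{i+j+1}]=1$ for $i\in\mathbb Z$, $j\in Y$. Sending $a$ to $a_0$ and $t$ to the shift of indices defines a homomorphism $\Delta_y\to H\rtimes\mathbb Z$, which takes $w_n$ to $[a_0,a_{n+1}]$.

No relation involves both $a_0$ and $a_{n+1}$. So killing the other generators maps $H$ onto the free group on these two, and $w_n$ has infinite order in $\Delta_y$. Finally, a nontrivial element of an infinite group fixes only a null set in the shift of that group. Q.E.D.

For Borel $A\subseteq2^\Gamma$ put
$$\partial A=\{u\mid su\in A\text{ for at least one eighth of the }s\in S\}.$$

**Lemma 8.** *If $m_y(A)\le1/16$ then $m_y(\partial A)\le m_y(A)/2$.*

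**Proof.** Let $Pf(u)=|S|^{-1}\sum_{s\in S}f(su)$. The functions of mean zero have an orthonormal basis of Walsh functions, indexed by the nonempty finite subsets of $\Lambda\times\Delta_y$. Since $\Lambda$ is torsion-free, it permutes these freely. So its representation on this space is a sum of copies of the regular representation. By Kesten's theorem [10], the norm $\eta$ of $P$ there satisfies $\eta^2=2047/1024^2<1/512$.

Take $f=1_A-m_y(A)$. Then $\|f\|^2\le m_y(A)$, and $Pf\ge1/16$ on $\partial A$. Hence $m_y(\partial A)\le256\,\eta^2m_y(A)\le m_y(A)/2$. Q.E.D.

# 2 Turing equivalence is not universal

The following theorem plays the part that Lemma 23 of [23] plays for strategies.

**Theorem 9.** *Let $\pi$ be a countable-to-one Borel homomorphism from $R$ to $\equiv_T$. Then for every $y\subseteq\omega$,*
$$m_y\{u\mid y\le_T\pi(u)\}>0 .$$

**Proof.** Fix $y$ and write $m=m_y$. Split $2^\Gamma$ into Borel sets $X_j$ on which $\pi$ is injective, and for $u\in X_j$ replace $\pi(u)$ by $0^j1^\frown\pi(u)$. This changes no degree, so we may assume that $\pi$ is injective.

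Say that a Turing functional $\Phi$ *tracks $g$ at $u$* if $\Phi(\pi(u))$ is total and equals $\pi(gu)$. For each $g$ and $u$ some functional does so. We want functionals that depend recursively on $g\in F$ and do not depend on $u$. Put $T=\{a^{\pm1},t^{\pm1}\}$.

(1) *There are functionals $\Theta_g$ $(g\in S\cup T)$ and a Borel set $D$ with $m(D)\le1/128$ such that, for all $u\notin D$ and $g\in S\cup T$, $\Theta_g$ tracks $g$ at $u$ and $\Theta_{g^{-1}}$ tracks $g^{-1}$ at $gu$.*

**Proof.** Fix $g$, and let $A_e$ be the set of $u$ for which $e$ is the least index of a functional tracking $g$ at $u$. Finitely many of the $A_e$ cover all but an arbitrarily small part of the space. Since $\pi$ is injective, their images are disjoint Borel sets. Approximate these images, for the measure $\pi_*m$, by disjoint clopen sets $C_e$. Let $\Theta_g$ run the $e$-th functional on oracles in $C_e$.

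Then $\Theta_g$ tracks $g$ outside a set of arbitrarily small measure. Take for $D$ the union of these finitely many sets and their translates by $S\cup T$. Q.E.D. (1)

(2) *There is a Borel set $K\supseteq D$ with $m(K)\le1/64$ and $\partial K\subseteq K$.*

**Proof.** Let $K_0=D$ and $K_{j+1}=D\cup\partial K_j$. These sets increase, and by Lemma 8 and induction each has measure at most $1/64$. Let $K$ be their union. As $S$ is finite, $\partial K=\bigcup_j\partial K_j\subseteq K$. Q.E.D. (2)

For $g\in F$ and a functional $\Phi$ define
$$\operatorname{Err}(\Phi,g)=\{u\mid u\notin K,\ gu\notin K,\text{ and }\Phi\text{ does not track }g\text{ at }u\}.$$
Define a new functional $\Phi^*$ as follows. On oracle $x$ and input $l$, run in parallel the computations
$$(\Theta_{s^{-1}}\circ\Phi\circ\Theta_s)(x)(l)\qquad(s\in S),$$
and output a value as soon as more than half of them have returned it. An index for $\Phi^*$ can be computed from one for $\Phi$.

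(3) $\operatorname{Err}(\Phi^*,g)\subseteq\partial\operatorname{Err}(\Phi,g)$.

**Proof.** Suppose that $u\notin K$, $gu\notin K$ and $u\notin\partial\operatorname{Err}(\Phi,g)$. Recall that $g$ commutes with every $s\in S$ and that $\partial K\subseteq K$. So each of the conditions
$$su\in K,\qquad g(su)=s(gu)\in K,\qquad su\in\operatorname{Err}(\Phi,g)$$
holds for fewer than one eighth of the $s\in S$. For each of the remaining $s$, which are more than half of $S$, the functional $\Phi$ tracks $g$ at $su$. Since neither $u$ nor $gu$ lies in $D$, (1) gives
$$\pi(u)\ \overset{\Theta_s}{\longmapsto}\ \pi(su)\ \overset{\Phi}{\longmapsto}\ \pi(gsu)=\pi(sgu)\ \overset{\Theta_{s^{-1}}}{\longmapsto}\ \pi(gu).$$
So a majority of the computations return $\pi(gu)(l)$, for every $l$. Thus $\Phi^*$ tracks $g$ at $u$. Q.E.D. (3)

Now define $\Phi_w$ for each word $w$ in the alphabet $T$. For the empty word it is the identity. For $c\in T$, obtain $\Phi_{cw}$ by applying the operation $*$ to $\Theta_c\circ\Phi_w$ exactly $3|w|+4$ times. An index for $\Phi_w$ is a recursive function of $w$, since only the finitely many indices from (1) enter the construction.

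(4) $m(\operatorname{Err}(\Phi_w,w))\le8^{-|w|}/32$.

**Proof.** We use induction on $w$. For the empty word the set is empty. Suppose $u$ lies outside $K\cup w^{-1}K\cup\operatorname{Err}(\Phi_w,w)$. Then $\Phi_w$ tracks $w$ at $u$. Also $wu\notin D$, so $\Theta_c$ tracks $c$ at $wu$. Hence
$$m(\operatorname{Err}(\Theta_c\circ\Phi_w,cw))\le\tfrac1{64}+\tfrac1{64}+\tfrac1{32}=\tfrac1{16}.$$
By (3) and Lemma 8, each application of $*$ halves this bound. After $3|w|+4$ applications it is $8^{-|w|-1}/32$. Q.E.D. (4)

There are $4^l$ words of length $l$, so the union of all the sets $\operatorname{Err}(\Phi_w,w)$ has measure at most $1/32$. Let $G$ consist of the points outside this union and outside $K$. Then $m(G)>9/10$, and

(5) *if $u\in G$ and $wu\notin K$, then $\Phi_w(\pi(u))=\pi(wu)$.*

Remove a null set from $G$ so that its points satisfy Lemma 7. By the Poincaré recurrence theorem we may remove a further null set, so that for every $u\in G$ and every $n$ there is $k\ge1$ with $w_n^ku\notin K$.

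(6) *Let $u\in G$ and $x=\pi(u)$. Then*
$$n\notin Y\iff\exists k\ge1\ \exists l\ \big(\Phi_{w_n^k}(x)(l)\text{ converges and differs from }x(l)\big).$$

**Proof.** If $n\in Y$, then $w_n^ku=u\notin K$ for every $k$. So $\Phi_{w_n^k}(x)=x$ for every $k$, by (5). If $n\notin Y$, take $k\geq1$ with $w_n^ku\notin K$. Then $\Phi_{w_n^k}(x)=\pi(w_n^ku)$ by (5). This differs from $x$, because $w_n^ku\ne u$ and $\pi$ is injective. Q.E.D. (6)

So the complement of $Y$ is r.e. in $x$. By the definition of $Y$, both $y$ and its complement are then r.e. in $x$. Hence $y\le_T\pi(u)$ for every $u\in G$. Q.E.D. (**Theorem 9**)

**Proof of Theorem 2.** Since $R\subseteq{\equiv_T}$, Turing equivalence is weakly universal. If $A$ contains the cone above $z$, then $x\mapsto x\oplus z$ is an injective homomorphism from $\equiv_T$ to ${\equiv_T}{\restriction}A$, so the latter is weakly universal too.

Conversely, suppose ${\equiv_T}{\restriction}A$ is weakly universal. Then $R$ has a countable-to-one Borel homomorphism into it. By Theorem 9, $A$ is cofinal, and so contains a cone.

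Finally suppose $\equiv_T$ were universal. Take a Borel reduction to it from the disjoint union of two copies of $R$. Let $A_0,A_1$ be the closures under $\equiv_T$ of the images of the two copies. These sets are Borel, and they are disjoint because the map is a reduction. Both are cofinal by Theorem 9, so both contain cones. But any two cones meet. Q.E.D.

Hjorth's question is thus answered by the pair $R\subseteq{\equiv_T}$.

**Proof of Theorem 3.** Let $\mu$ be the measure. Take a Borel reduction $\theta$ of $E$ to $R$. It is a countable-to-one homomorphism from $E$ to $\equiv_T$. Each $\theta(v)$ computes only countably many reals, so by Fubini's theorem there is a $y$ for which
$$C=\{v\mid y\not\le_T\theta(v)\}$$
is $\mu$-conull. This set is Borel and $E$-invariant. If $\rho$ were a countable-to-one Borel homomorphism from $R$ to $E{\restriction}C$, then $\theta\circ\rho$ would contradict Theorem 9. Q.E.D.

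**Remark 10.** Arithmetic equivalence also satisfies a cone theorem, and yet it is universal [14]. There is no conflict. If the $\Theta_g$ are arithmetical operators, the number of jumps used by $\Phi_w$ grows with $w$. The argument then recovers $y$ only from $\pi(u)^{(\omega)}$.

**Remark 11.** Injectivity is essential in (1), where it allows $\pi(u)$ to determine which functional to run. For this reason the proof does not reach Martin's Conjecture itself, which concerns arbitrary Turing invariant functions.

# 3 (U) is as strong as Borel Determinacy

We argue in $\Pi^1_1\text{-}\mathrm{CA}_0$. The proof of Theorem 9 can be carried out there. Besides explicit constructions it uses only the Lusin–Novikov theorem, the regularity of Borel measures, Kesten's bound and Poincaré recurrence. The universality of $R$ is also provable there.

Suppose Borel Determinacy fails. By Lemma 5, fix $z$ and a limit ordinal $\lambda>\omega$ recursive in $z$ for which there is no $(z,\lambda)$-gap. We construct a partition of $R$ that refutes $(\mathrm U)$.

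**Definition 16.** A *pseudo-level* is the complete theory, in the language with a constant for $z$, of a pointwise definable $\omega$-model of
$$\mathrm{KP}+V=L[z]+\text{“there is no }(z,\lambda)\text{-gap”}.$$

We identify a pseudo-level with its model. The set of pseudo-levels is arithmetical in $z$, and every real of a pseudo-level is recursive in it. The wellfounded part of a pseudo-level $M$ contains $\lambda$, and hence every set to which $M$ assigns a rank below $\lambda$.

The *indices* of $M$ are its limit ordinals, together with a last index $\infty$. Following [7], put
$$S^M_c=(V_\lambda\cap L_c[z])^M,\qquad S^M_\infty=(V_\lambda)^M.$$
These are collections of actual sets. Since $M$ has no gap, $S^M_c$ increases strictly with $c$.

An index $c$ of $M$ is *matched in $N$* if $S^M_c=S^N_b$ for some index $b$ of $N$. Write $M\succ N$ if the indices of $M$ that are not matched in $N$ have a least member. Equality between members of $(V_\lambda)^M$ and $(V_\lambda)^N$ is decided by an arithmetical recursion along $\lambda$. So $\succ$ is a Borel relation.

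**Lemma 17.** *Let $M=L_\delta[z]$ and $N$ be distinct pseudo-levels, and let the wellfounded part of $N$ have height $\beta\le\delta$. Then $M\succ N$ and $N\not\succ M$.*

**Proof.** Regard the last index of $M$ as $\delta$. For limit $c<\beta$ we have $S^N_c=S^M_c$.

If $N$ is wellfounded, then $\beta<\delta$. Every index of $N$ is matched in $M$, while $\beta+\omega$ is not matched in $N$. This gives both claims.

Suppose $N$ is illfounded, and count $\infty$ among its nonstandard indices. There is no least nonstandard index. Given a nonstandard $b$, choose a nonstandard $b'<b$. Then
$$S^M_\beta=\bigcup_{c<\beta}S^N_c\subseteq S^N_{b'}\subsetneq S^N_b .$$
Also $S^N_c\subsetneq S^M_\beta$ for standard $c$. So $\beta$ is not matched in $N$, and $M\succ N$ because $M$ is wellfounded.

If $N$ had a least unmatched index, that index would be nonstandard. An infinite descending sequence of indices below it would then be matched in $M$. This would give an infinite descending sequence in $M$, which is impossible. Q.E.D.

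Let $B$ be the set of $x$ that compute an even pseudo-level $M$ such that $M\succ N$ for every other pseudo-level $N\le_Tx$. This set is Borel and Turing invariant, hence $R$-invariant.

**Lemma 18.** *Let $\delta$ be admissible, let $L_\delta[z]$ be pointwise definable, and let $y$ be its theory. Suppose $y\le_Tx$ and $x\in\Delta^1_1(y)$. Then $x\in B$ if and only if $L_\delta[z]$ is even.*

**Proof.** As there are no gaps, $y$ is a pseudo-level. It belongs to $L_{\delta^+}[z]$, and therefore so do $x$ and its jump $x'$.

Let $N\le_Tx$ be a pseudo-level whose wellfounded part has height $\beta$. If $\beta\ge\delta^+$ then $x'\in N$, so $x'\le_TN\le_Tx$, which is absurd. Since $\beta$ is admissible, $\beta\le\delta$.

By Lemma 17, $y\succ N$ and $N\not\succ y$ for all such $N\ne y$. So $y$ is the unique pseudo-level recursive in $x$ that stands in the relation $\succ$ to all the others. Q.E.D.

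**Proof of Theorem 1.** By $(\mathrm U)$ there is a Borel reduction $\pi$ of $R$ to $R{\restriction}B$ or to $R{\restriction}(2^\Gamma\setminus B)$. The existence of such a reduction is a $\Sigma^1_2(z)$ statement. By Shoenfield absoluteness we may take $\pi$ to have a code $p\in L[z]$.

Let $\delta_0,\delta_1$ be given by Lemma 6, and let $y_i$ be the theory of $L_{\delta_i}[z]$. Then $p\le_Ty_i$, so the set
$$\{u\mid y_i\le_T\pi(u)\}$$
is $\Delta^1_1(y_i)$. By Theorem 9 it has positive $m_{y_i}$-measure, so it has a member $u_i\in\Delta^1_1(y_i)$. Then $x_i=\pi(u_i)$ satisfies $y_i\le_Tx_i$ and $x_i\in\Delta^1_1(y_i)$.

Exactly one of the two levels is even. By Lemma 18, exactly one of $x_0,x_1$ lies in $B$. So the range of $\pi$ meets both $B$ and its complement, a contradiction. Q.E.D. (**Theorem 1**)

With Friedman's theorem on the unprovability of Borel Determinacy [7], this gives:

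**Corollary 19.** *$(\mathrm U)$ is not provable in second order arithmetic, nor in Zermelo set theory with choice.*

A precedent for using levels of $L$ to defeat a Borel function, rather than a strategy, is Friedman's theorem on symmetric Borel sets [8].

# 4 (U) for $\Sigma^0_5$ sets is beyond $\Delta^1_3\text{-}\mathrm{CA}_0+\mathbf{AQI}$

Low in $L$, Welch's method exposes an illfounded model more cheaply than $\succ$ does. We use three of his results, and take $z=\varnothing$.

* There is a limit $\kappa$ of admissibles, below the least model of $\mathrm{ZF}^-$, such that the reals of $L_\kappa$ form a $\beta$-model of $\Delta^1_3\text{-}\mathrm{CA}_0+\mathbf{AQI}$ in which $\Sigma^0_3$-Determinacy fails [23, Theorem 16]. Here $\mathbf{AQI}$ asserts that every arithmetical quasi-inductive definition converges.
* Below the least model of $\mathrm{ZF}^-$, the levels $J_\alpha$ satisfy $V=\mathrm{HC}$ and have a uniformly defined, parameter-free $\Sigma_2$ Skolem function $h$ [23, Theorem 4, after S. D. Friedman].
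* Suppose an $\omega$-model of $\mathrm{KP}+V=L$ has wellfounded part $L_\beta$, standard ordinals $\zeta_0\le\zeta_1\le\cdots$ and nonstandard ordinals $b_0>b_1>\cdots$, and satisfies $L_{\zeta_i}\prec_{\Sigma_2}L_{b_i}$ for all $i$. Then every $\Sigma^0_3$ game has a winning strategy definable over $L_\beta$ [24, Theorem 2.7]. In particular $\beta\ge\kappa$.

In this section a *pseudo-level* is the theory of a pointwise definable $\omega$-model of $\mathrm{KP}+V=L$ which believes that each $J_\alpha$ satisfies $V=\mathrm{HC}$ and has $h$ as a $\Sigma_2$ Skolem function. Write $T^2_b$ for the parameter-free $\Sigma_2$-theory of $J_b$. The following lemma is the search from [23, Lemma 23], in the form we need.

**Lemma 20.** *Let $N$ be an illfounded pseudo-level whose wellfounded part has height $\beta<\kappa$. Then $N\oplus T^2_\beta$ computes an infinite descending sequence of ordinals of $N$.*

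**Proof.** Suppose $b$ is nonstandard and $T^2_b\subseteq T^2_\beta$. The parameter-free values of $h$ in $J^N_b$ form a transitive $\Sigma_2$-elementary substructure $J^N_\zeta$. The order relations between its ordinals are expressed by $\Sigma_2$ sentences, which hold in $L_\beta$. So $\zeta$ is standard. Both $J^N_\zeta$ and $J^N_b$ are then levels of the $L$-hierarchy of $N$.

If such $b$ occurred below every nonstandard ordinal, we could choose a descending sequence of them and thin it out to make the $\zeta$'s nondecreasing. That would give $\beta\ge\kappa$. So there is a nonstandard $b_0$ such that $T^2_b\not\subseteq T^2_\beta$ for all nonstandard $b\le b_0$.

Given such a $b$, search for a sentence $\exists v\,\psi(v)$ in $T^2_b\setminus T^2_\beta$, with $\psi$ being $\Pi_1$, and for a witness $v\in J^N_b$. This $v$ is not in $L_\beta$, since $\psi(v)$ would persist downwards. So the least $b'$ with $v\in J^N_{b'+1}$ is a nonstandard ordinal below $b$. Repeat with $b'$. Q.E.D.

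**Theorem 21.** $\Delta^1_3\text{-}\mathrm{CA}_0+\mathbf{AQI}$ *does not prove $(\mathrm U)$ for $\Sigma^0_5$ invariant sets.*

**Proof.** Call a pseudo-level $N\le_Tx$ *sound for $x$* if $x$ computes no infinite descending sequence of its ordinals. This is a $\Pi^0_3$ condition on $x$ and an index for $N$. Let $B_0$ be the set of $x$ for which some even $M$ is sound for $x$, and every $N$ sound for $x$ is either $M$ or the theory of a level of $M$. Then $B_0$ is $\Sigma^0_5$ and Turing invariant.

Let $y$ be the theory of a pointwise definable admissible $L_\delta$ with $\delta<\kappa$, and suppose $y\le_Tx\in\Delta^1_1(y)$. As in Lemma 18, the wellfounded part of any pseudo-level $N\le_Tx$ has height $\beta\le\delta$. Then $T^2_\beta\le_Ty$, so by Lemma 20, $N$ is sound for $x$ exactly when it is wellfounded. Hence $x\in B_0$ if and only if $L_\delta$ is even.

Let $\pi$ be a Borel reduction of $R$ to itself with a code in $L_\kappa$. The ordinals given by Lemma 6 are below $\kappa$. So, as in the proof of Theorem 1, the range of $\pi$ meets both $B_0$ and its complement. The reals of $L_\kappa$ form a $\beta$-model, so this also holds there, and $(\mathrm U)$ fails there for $B_0$. Q.E.D.
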